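\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}

\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cO{\mathcal{O}}
\newcommand\cV{\mathcal{V}}
\newcommand\fF{\mathfrak{F}}
\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\com{\mathbb{C}}
\newcommand\p{\mathbb{P}}
\newcommand\lef{\mathbb{L}}
\newcommand\pt{\mathrm{pt}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator\homm{Hom}
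\DeclareMathOperator\perf{Perf}
\DeclareMathOperator\ind{Ind}
\DeclareMathOperator\res{Res}
\DeclareMathOperator\co{Cone}
\DeclareMathOperator\fib{Fib}
\DeclareMathOperator\jac{Jac}
\DeclareMathOperator\spe{Spec}

\begin{document}

\title{Exceptional extensions of derived categories: geometric realizations, Hodge numbers, and Orlov's conjecture for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ and $Z$ be smooth projective complex varieties, $n=\dim Z>0$, and suppose that the $K$-motive of $X$ is a summand of a sum of copies of that of $Z$. We embed the derived category of $X$ into that of a rational variety $Y$ with $h^{p,q}(Y)\le h^{n,0}(Z)$ for all $p-q=n$, however many copies are needed.

If $Z$ is a curve, then every non-zero odd cohomology group of $Y$ is a single copy of $H^1(Z)$. In this case a curve $X$ satisfies our hypothesis if and only if its Jacobian is a direct factor of a power of the Jacobian of $Z$. In particular, the derived category of the Klein quartic embeds into that of a variety whose odd Betti numbers are all at most $2$. Thus Orlov's conjecture on fully faithful functors and motives fails already for curves. For threefolds it fails even if any fixed number of Tate twists is allowed.

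The main tool is a geometric realization of extensions by exceptional objects that uses the extended category only once.
\end{abstract}

\tableofcontents

\section*{Introduction}

We study what a fully faithful functor $D(X)\to D(Y)$ between derived categories of smooth projective varieties says about the degrees in which the cohomology of $X$ appears in that of $Y$. Orlov proved that in this situation the rational Chow motive $h(X)_\q$ is a summand of a finite sum of Tate twists of $h(Y)_\q$ (see Proposition 1 of \cite{orlmot} and its proof; cf. also \cite{tab}). He conjectured that one twist is enough, i.e., that
\begin{equation}\label{conj}
h(X)_\q\otimes \lef^{k}\ \text{ is a direct summand of }\ h(Y)_\q\ \text{ for some } k\in\z.
\end{equation}
This is Conjecture 2 of \cite{orlmot}.

The conjecture holds for the functors that come from projective bundles and blow-ups. It also holds if $X$, $Y$, and the support of the kernel have the same dimension (Theorem 1 of \cite{orlmot}). The case where $X$ is a curve has received special attention because of the rationality problem. Bernardara and Bolognesi \cite{bb} showed, for a class of threefolds $Y$ that includes standard conic bundles over rational surfaces, that the Jacobian of such a curve appears in the intermediate Jacobian of $Y$. Assertion (\ref{conj}) predicts the same, up to isogeny, for one of the intermediate Jacobians of an arbitrary $Y$.

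We prove that the multiplicities can always be spread over different degrees. Say that $X$ is {\it $K$-dominated} by a variety $Z_0$ if its integral $K$-motive is a summand of a sum of copies of that of $Z_0$. Let $n=\dim Z_0>0$. Our main result (Theorem \ref{main}) embeds $D(X)$ into $D(Y)$ for a rational variety $Y$ with
$$h(Y)\cong \bigoplus_{i=a}^{a+m}h(Z)\otimes\lef^i\ \oplus\ (\text{twists of motives of varieties of dimension}<n),$$
where $Z$ is birational to $Z_0$. Each twist of $h(Z)$ in the first sum occurs once. For $n=1$ there is a converse (Corollary \ref{curves}).

It follows that (\ref{conj}) is false when $X$ is the Klein quartic. Indeed, we find a $Y$ whose non-zero intermediate Jacobians are all elliptic curves. Moreover, for every $s$ there is an embedding with $\dim X=3$ such that $h(X)_\q$ is not a summand of any sum of $s$ twists of $h(Y)_\q$. Our results say nothing about Conjecture 1 of \cite{orlmot}, which concerns equivalences.

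The proof has two parts. First we embed $D(X)$ into a category obtained from $D(Z\times\p^m)$ by adding exceptional objects. This step is a relative form of a theorem of Efimov \cite{ef}: a smooth and proper category embeds into one with a full exceptional collection if the class of its diagonal is a combination of external products. From that paper we borrow the use of Thomason's classification of dense subcategories. Our argument works directly with glued categories.

Next we have to place the extended category inside a variety. Orlov's gluing theorem \cite{orlglue} does so by means of projective bundles of large rank over $Z\times \p^m$. These bundles create exactly the multiplicities that we must avoid. We use constructions of Orlov's type only over an ambient variety $M$ that has a smaller motive, and we attach $Z\times\p^m$ once, at the very end, by the Cayley trick (see \cite{orllg} and \cite{kkll}). A priori this gives only gluing functors that factor through $D(M)$. The key point (Theorem \ref{real}) is that these special extensions contain all the others, provided that $M$ retracts onto the subvariety \'etale locally.

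The paper is organized as follows. In \S\ref{sprel} we recall the gluing of differential graded categories and discuss $K$-domination. In \S\ref{sdef} we attach to a functor a bimodule, its {\it defect}, and show how to change the defect by adding exceptional objects. In \S\ref{sgeom} we prove the realization theorem. In \S\ref{smain} we deduce the main result and its consequences. In \S\ref{slast} we comment on the limits of these results.

\begin{notat}
The ground field is $\com$. A {\it variety} is smooth, projective, and connected. We write $h(V)$ for the integral Chow motive of a variety $V$, $\lef$ for the Lefschetz motive, and $D(V)$ for the differential graded (DG) category of perfect complexes on $V$. For a vector bundle $\cV$ the projective bundle $\p(\cV)$ is normalized so that the direct image of $\cO(1)$ is $\cV$.

All functors and tensor products are derived. The complex of morphisms in a DG category $\cC$ is denoted by $\cC(x,y)$ or $\homm(x,y)$. We put $\fib(f)=\co(f)[-1]$. In a semiorthogonal decomposition $\langle\cC_1,\cC_2\rangle$ there are no morphisms from $\cC_2$ to $\cC_1$. A {\it generator} of a triangulated category is an object that generates it as a thick subcategory.

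A $(\cC_1,\cC_2)$-bimodule $N$ assigns to $x\in\cC_1$, $y\in \cC_2$ a complex $N(x,y)$ that is contravariant in $x$ and covariant in $y$. We put $(N\otimes_{\cC}N')(x,y)=N(x,-)\otimes_\cC N'(-,y)$. Morphisms of bimodules are taken in the derived category. When an actual map of complexes is needed, we replace the source by a cofibrant bimodule.
\end{notat}

\section{Gluing of categories; $K$-domination}\label{sprel}

In \ref{ssat} we list the facts on DG categories that will be used below. In \ref{sdom} and \ref{seul} we prepare the $K$-theoretic input for the main theorem.

\subsection{Smooth and proper categories: a reminder}\label{ssat}

We denote by $\perf(\cC)$ the DG category of perfect right $\cC$-modules. A smooth and proper $\cC$ is called {\it saturated} if $\cC\to\perf(\cC)$ is a quasi-equivalence. By a functor with saturated target we mean a DG functor defined on a cofibrant model of the source.

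The {\it gluing} $\cC_1\sqcup_\varphi\cC_2$ along a $(\cC_1,\cC_2)$-bimodule $\varphi$ is the DG category formed by the full subcategories $\cC_1$ and $\cC_2$, with $\homm(x,y)=\varphi(x,y)$ and $\homm(y,x)=0$ for $x\in\cC_1$, $y\in\cC_2$.

\begin{pr}\label{known}
1. For varieties $V,V'$ the category $D(V)$ is saturated, and functors $D(V)\to D(V')$ correspond to objects of $D(V\times V')$.

2. A module or bimodule over smooth and proper categories is perfect if and only if each of its values has finite-dimensional total cohomology. Saturated categories have generators, and functors between them have both adjoints.

3. The gluing of smooth and proper $\cC_1,\cC_2$ along a perfect bimodule $\varphi$ is smooth and proper. Up to quasi-equivalence it depends only on the isomorphism class of $\varphi$. We have $\perf(\cC_1\sqcup_\varphi\cC_2)=\langle\perf(\cC_1),\perf(\cC_2)\rangle$.

Conversely, let $\cC_1,\cC_2$ be saturated full subcategories of a saturated $\cC$, with no morphisms from $\cC_2$ to $\cC_1$. Then they generate $\perf(\cC_1\sqcup_\varphi\cC_2)$, where $\varphi(x,y)=\cC(x,y)$.

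4. Let $T'$ be a strictly full triangulated subcategory of an essentially small triangulated category $T$, and suppose that every object of $T$ is a summand of an object of $T'$. Then an object belongs to $T'$ if and only if its class belongs to the image of $K_0(T')\to K_0(T)$.
\end{pr}
\begin{proof}
For 1 and 2 see \cite{toen} and \cite{tv}. For 3 see \S3 of \cite{orlglue} or \S4 of \cite{kl}. Assertion 4 is Theorem 2.1 of \cite{thom}.
\end{proof}

\begin{defi}
A smooth and proper $\cC$ is an {\it exceptional extension} of its full subcategory $\cB$ if $\perf(\cC)$ has a semiorthogonal decomposition that consists of $\perf(\cB)$ and of exceptional objects.
\end{defi}

By means of mutations \cite{bk} we can move all the exceptional objects to either side of $\perf(\cB)$. So both orthogonals to $\perf(\cB)$ have full exceptional collections.

\subsection{$K$-domination}\label{sdom}

\begin{defi}
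A variety $X$ is {\it $K$-dominated} by a variety $Z$ if there exist functors $u_i:D(X)\to D(Z)$ and $w_i:D(Z)\to D(X)$, $1\le i\le r$, such that
$$\textstyle\sum_i[w_i\circ u_i]=[\id]\quad\text{in }K_0(X\times X).$$
\end{defi}

Every class in $K_0$ is the class of an object. Hence the definition says that the $K$-motive of $X$ (see \cite{go}) is a summand of a sum of copies of the $K$-motive of $Z$.

\begin{pr}\label{dom}
1. $K$-domination is transitive and compatible with products of varieties.

2. $X$ is $K$-dominated by $Z$ if $D(X)$ embeds fully faithfully into $D(Z)$; for example, if there is a birational morphism $Z\to X$. The same is true if $D(X)$ has a semiorthogonal decomposition into copies of $D(Z)$ and exceptional objects.

3. A curve $X$ is $K$-dominated by a curve $C$ if and only if the abelian variety $\jac(X)$ is a direct factor of a power of $\jac(C)$. Here polarizations are ignored.
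\end{pr}
\begin{proof}
1. Compose the given functors, or take their external products.

2. A fully faithful functor has a kernel by \cite{orlk3}, and its composition with an adjoint is the identity. Given a semiorthogonal decomposition, the identity is an iterated extension of the projection functors. Lastly, a functor that factors through $D(\pt)$ factors through $D(Z)$, because $Z$ has a point.

3. We identify $\jac(X)(\com)$ with the group of classes of rank and degree zero in $K_0(X)$. The group $K_0(X\times C)$ is generated by $[\cO]$ and the structure sheaves of curves and points. The classes of $\cO$ and of points act on $\jac(X)$ by zero. So a class $\xi$ induces the homomorphism $\jac(X)\to\jac(C)$ given by the divisorial correspondence $c_1(\xi)$. This proves the `only if' part.

Recall that divisorial correspondences give all homomorphisms of Jacobians, and that only external products of line bundles give zero. Thus, if $\jac(X)$ is a direct factor of $\jac(C)^r$, we can choose $u_i,w_i$ so that $\xi=[\id]-\sum[w_iu_i]$ acts on $\jac(X)$ by zero. Then $\det\xi$ is an external product. After subtracting $[\det \xi]$ and a multiple of $[\cO]$ from $\xi$ we get a combination of classes of points. Hence $\xi$ is a sum of classes of external products. The corresponding functors factor through $D(\pt)$, and so through $D(C)$.
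\end{proof}

\subsection{The Euler form of a projective space}\label{seul}

The functors $u_i$ and $w_i$ above need not be adjoint. We correct this by multiplying $Z$ by a single projective space.

\begin{lem}\label{lattice}
For every $r$ there exist $m$ and classes $e_i,f_i\in K_0(\p^m)$, $1\le i\le r$, such that
$$\chi(f_j,e_i)=\delta_{ij},\qquad \chi(e_i,f_j)=\chi(e_i,e_j)=\chi(f_i,f_j)=0\quad\text{for all }i,j.$$
\end{lem}
\begin{proof}
We have $K_0(\p^m)=\z[x]/(x^{m+1})$, where $x$ is the class of a hyperplane. The form $\chi$ is unimodular, and $\chi(x^a,x^b)=0$ for $a+b>m$. Serre duality gives $\chi(e,f)=(-1)^m\chi(\kappa f,e)$ for $\kappa=(1-x)^{-m-1}$.

Let $m+1$ be the product of all primes less than $d$, and put $b=\lfloor m/2\rfloor+1$. We take $d$ so large that $b+rd\le m+1$. Put $f_j=x^{b+(j-1)d}$; then $\chi(f_i,f_j)=0$. Modulo a prime $p$ the element $\kappa-1$ equals a unit times $x^p$ if $p\mid m+1$, and a unit times $x$ otherwise. So the $2r$ elements $f_j$, $(\kappa-1)f_j$ have distinct $x$-adic orders modulo $p$, all at most $m$. Therefore the elements $f_j,\kappa f_j$ are linearly independent modulo every prime, i.e., they form part of a basis.

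By unimodularity there are $e_i'$ with $\chi(f_j,e'_i)=\delta_{ij}$ and $\chi(\kappa f_j,e'_i)=0$. The second equality means that $\chi(e'_i,f_j)=0$. It remains to put $e_i=e'_i-\sum_j\chi(e'_i,e'_j)f_j$.
\end{proof}

\begin{pr}\label{isom}
If $X$ is $K$-dominated by $Z$, then for some $m$ there is a functor $\pi:D(Z\times\p^m)\to D(X)$ whose right adjoint $F$ satisfies $[\pi F]=[\id]$ in $K_0(X\times X)$.
\end{pr}
\begin{proof}
Let $E_i,F_i\in D(\p^m)$ represent the classes $e_i,f_i$ of the lemma. Denote left and right adjoints by the superscripts $L$ and $R$. Put
$$F(x)=\bigoplus_i \bigl(w_i^R(x)\boxtimes E_i\bigr)\oplus \bigl(u_i(x)\boxtimes F_i\bigr).$$
Its left adjoint is given by
$$\pi(z\boxtimes t)=\bigoplus_i\bigl(w_i(z)\otimes\homm(t,E_i)^*\bigr)\oplus\bigl(u_i^L(z)\otimes\homm(t,F_i)^*\bigr).$$
The lemma gives $[\pi F]=\sum_{i,j}\chi(f_j,e_i)[w_iu_j]=[\id]$.
\end{proof}

\section{Categories over $\cA$ and their defects}\label{sdef}

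Throughout this section $\cA$ is a saturated DG category and $\Delta=\cA(-,-)$ is its diagonal bimodule. We write the tensor product over $\cA$ as juxtaposition. In \ref{sjoin} we define the defect and compute it for gluings. In \ref{sind} we lift bimodules from $\cA$ to glued categories. The main result is Theorem \ref{change}; its two applications are given in \ref{sappl}.

\subsection{The defect; joins}\label{sjoin}

An {\it $\cA$-category} is a smooth and proper DG category $\cC$ together with a DG functor $\pi:\cC\to\cA$. For $\cA$-categories $\cC_1,\cC_2$ we have the restriction functor $\res$ from $\cA$-bimodules to $(\cC_1,\cC_2)$-bimodules. Its left adjoint is
$$\ind N=\cA(-,\pi-)\otimes_{\cC_1}N\otimes_{\cC_2}\cA(\pi-,-).$$
Both functors preserve perfect bimodules.

\begin{defi}
1. We put $J(\cC)=\ind \cC(-,-)$. The {\it defect} $K(\cC)$ is the cone of the composition map $\varepsilon$; so there is a distinguished triangle
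$$J(\cC)\xrightarrow{\varepsilon}\Delta\xrightarrow{\eta}K(\cC)\xrightarrow{\delta}J(\cC)[1].$$

2. Let $H=\res\Delta$, and let $\mu:\varphi\to H$ be a morphism of perfect $(\cC_1,\cC_2)$-bimodules. Then $\mu$ makes $\cC_1\sqcup_\varphi\cC_2$ into an $\cA$-category. For $\mu=\id_H$ we call this category the {\it join} and denote it by $\cC_1*\cC_2$.
\end{defi}

The join is associative; $\cC^{*l}$ will denote the join of $l$ copies of $\cC$. If $\cC$ is saturated and $F$ is right adjoint to $\pi$, then $J(\cC)(x,y)=\cA(x,\pi Fy)$ and $\varepsilon$ is the counit.

Part 2 of the following statement is a form of Seidel's description of a composition of twist functors in terms of a directed subcategory (see \cite{sei}).

\begin{pr}\label{join}
Put $J_i=J(\cC_i)$ and $K_i=K(\cC_i)$, so that $\ind H=J_1J_2$.

1. $J(\cC_1\sqcup_\varphi\cC_2)$ is the homotopy pushout of $J_1\leftarrow\ind\varphi\to J_2$. The two arrows are $(1\otimes\varepsilon)\circ\ind\mu$ and $(\varepsilon\otimes1)\circ\ind\mu$.

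2. $K(\cC_1*\cC_2)\cong K_1K_2$. The inclusions of $\cC_1$ and $\cC_2$ induce $1\otimes\eta$ and $\eta\otimes1$, respectively.

3. If $\varphi\to H\xrightarrow{\nu}N$ is a distinguished triangle, then $K(\cC_1\sqcup_\varphi\cC_2)$ is the fibre of the composition
$$K_1K_2\xrightarrow{\delta\otimes\delta}\ind H[2]\xrightarrow{\ind\nu}\ind N[2].$$

4. If $K(\cC)=0$, then $a\mapsto\cA(\pi-,a)$ is a fully faithful functor $\cA\to\perf(\cC)$.
\end{pr}
\begin{proof}
1. We compute $J(\cC)$ by the bar complex. It is spanned by the chains $a[f_1|\dots|f_k]a'$, where the $f_i$ are composable arrows of $\cC$ and $a,a'$ are arrows of $\cA$. For $\cC=\cC_1\sqcup_\varphi\cC_2$ a chain either lies in one of the $\cC_i$ or contains exactly one arrow from $\varphi$. Chains of the first kind form the subcomplex $J_1\oplus J_2$. The quotient is the bar complex for $\ind\varphi[1]$. The differential of a chain of the second kind has a component of the first kind only if its arrow from $\varphi$ is the first or the last one. That component is obtained by applying $\mu$ to this arrow and composing it with $a$ or $a'$. This is the assertion.

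2. By part 1, $K(\cC_1*\cC_2)$ is the total complex of $J_1J_2\to J_1\oplus J_2\to\Delta$. This is the tensor product of the cones of $J_1\to\Delta$ and $J_2\to\Delta$.

3. The map $K(\cC_1\sqcup_\varphi\cC_2)\to K(\cC_1*\cC_2)$ is the identity on the common subcomplex $\co(J_1\oplus J_2\to\Delta)$. On the quotients it is $\ind\mu[2]$. The projection of $K_1K_2$ onto its quotient is $\pm\delta\otimes\delta$.

4. The modules $\cA(\pi-,a)$ are perfect by part 2 of Proposition \ref{known}. By adjunction, the complex of morphisms between two of them is $\homm(J(\cC)(-,a),\Delta(-,a'))$. If $\varepsilon$ is an isomorphism, this is $\cA(a,a')$.
\end{proof}

\subsection{Induced bimodules}\label{sind}

\begin{lem}\label{full}
Let $\cC_1=\cE_1*\cI_1$ and $\cC_2=\cI_2*\cE_2$. Let $Q$ and $N$ be $(\cC_1,\cC_2)$-bimodules induced from $(\cE_1,\cE_2)$ and from $(\cI_1,\cI_2)$, respectively. Then $\ind$ gives a bijection between morphisms $Q\to N$ and morphisms $\ind Q\to\ind N$.
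\end{lem}
\begin{proof}
Write $N=\cC_1\otimes_{\cI_1}N_0\otimes_{\cI_2}\cC_2$. By adjunction it suffices to check that $N(x,y)\to(\ind N)(\pi x,\pi y)$ is a quasi-isomorphism for $x\in\cE_1$ and $y\in\cE_2$. This holds because $\cC_1(x,u)=\cA(\pi x,\pi u)$ for $u\in\cI_1$, and $\cC_2(v,y)=\cA(\pi v,\pi y)$ for $v\in\cI_2$.
\end{proof}

Now let $\cE$ be an $\cA$-category whose image contains a generator of $\cA$. We denote by $\fF_1=\fF_1(\cE)$ the class of $\cA$-bimodules isomorphic to $\ind N$ for a perfect $(\cE,\cE)$-bimodule $N$. Inductively, $\fF_{l+1}$ consists of the cones of morphisms from objects of $\fF_1$ to objects of $\fF_l$.

\begin{pr}\label{induced}
Put $\sigma=K(\cE)$.

1. The classes $\fF_l$ increase with $l$ and are closed under shifts and finite sums. The cone of a morphism from an object of $\fF_k$ to an object of $\fF_l$ lies in $\fF_{k+l}$. A perfect bimodule lies in some $\fF_l$ if and only if its class in $K_0$ is an integral combination of classes of objects of $\fF_1$.

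2. If $W\in\fF_l$, then $\sigma W\in \fF_l$ and $W\sigma\in\fF_l$.

3. Every object of $\fF_l$ is induced from a perfect $(\cE^{*l},\cE^{*l})$-bimodule.

4. The morphism $\eta:\Delta\to K(\cE^{*d})$ is zero for some $d$.
\end{pr}
\begin{proof}
1. The first claim is clear, and the second follows from the octahedral axiom. So the union of the $\fF_l$ is a triangulated subcategory. It contains $\cA(-,G)\otimes\cA(G,-)$ for a generator $G$ of $\cA$, and this bimodule is a generator of the category of perfect bimodules. Now apply part 4 of Proposition \ref{known}.

2. Consider the $(\cA,\cE)$-bimodule $P=\cA(-,\pi-)$, and let $H=\res\Delta$. If we restrict the second variable to $\cE$, then $\varepsilon$ becomes the map $P\otimes_\cE H\to P$. It has a section induced by $\cE(-,-)\to H$. Hence
\begin{equation}\label{restr}
\eta(-,\pi-)=0,\qquad \sigma(-,\pi-)\cong P\otimes_\cE\overline H,
\end{equation}
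where $\overline H=\co(\cE(-,-)\to H)[1]$. It follows that $\sigma\ind N\cong\ind(\overline H\otimes_\cE N)$. The argument for multiplication on the right is symmetric. The case $l>1$ follows by induction.

3. Let $W=\co(g:I\to W')$ with $I\in\fF_1$ and $W'\in\fF_l$. Put $\cC_1=\cE*\cE^{*l}$ and $\cC_2=\cE^{*l}*\cE$. By induction we can write $I=\ind Q$ and $W'=\ind N$ for perfect $Q,N$ as in Lemma \ref{full}. The lemma lifts $g$ to a morphism $Q\to N$, and $W$ is induced from its cone.

4. By (\ref{restr}), the functor $\res$ kills each of the maps $1\otimes\eta:\sigma^k\to\sigma^{k+1}$. So the composition of such a map with any morphism from an object of $\fF_1$ is zero. By induction on $d$, a composition of $d$ of these maps annihilates any morphism from an object of $\fF_d$. By part 1 we have $\Delta\oplus\Delta[1]\in\fF_d$ for some $d$. Hence $\Delta\to\sigma^d=K(\cE^{*d})$ is zero.
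\end{proof}

\subsection{Changing the defect}\label{schange}

\begin{defi}
An $\cA$-category $\cE$ is {\it large} if $\perf(\cE)$ has a full exceptional collection, the image of $\cE$ contains a generator of $\cA$, and $\eta:\Delta\to K(\cE)$ is zero.
\end{defi}

For $G\in\cA$ let $\com_G$ be the $\cA$-category with one object, which has endomorphism algebra $\com$ and is mapped to $G$. Suppose that $\cE'$ is a join of $\cA$-categories with full exceptional collections, one of which is $\com_G$ for a generator $G$. Then some $\cE'^{*d}$ is large, by part 4 of Proposition \ref{induced}.

\begin{theo}\label{change}
Let $\cB$ be an $\cA$-category, let $\cE$ be a large $\cA$-category, and put $\sigma=K(\cE)$. Let
$$\theta:\sigma^{l+1}K(\cB)\sigma^{l+1}\to W$$
be any morphism with $W\in\fF_l(\cE)$. Then there is an $\cA$-category $\cC$ with $K(\cC)\cong\fib(\theta)$ that contains $\cB$ and $\cE$ as full subcategories over $\cA$ and is an exceptional extension of $\cB$.
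\end{theo}
\begin{proof}
Put
$$\cI_1=\cE^{*l}*\cB,\quad \cC_1=\cE*\cI_1,\qquad \cI_2=\cE^{*l},\quad \cC_2=\cI_2*\cE.$$
In the notation of Proposition \ref{join}, the source of $\theta$ is $K_1K_2$. By part 3 of Proposition \ref{induced} we have $W\cong\ind N[2]$ for a perfect $(\cC_1,\cC_2)$-bimodule $N$ induced from $(\cI_1,\cI_2)$. We will find $\nu:H\to N$ such that $\theta=\ind\nu\circ(\delta\otimes\delta)$. Then, by part 3 of Proposition \ref{join}, the gluing $\cC$ of $\cC_1$ and $\cC_2$ along $\fib(\nu)$ has all the required properties.

We have $H=H_1H_2$, where $H_1=\cA(\pi-,-)$ is a $(\cC_1,\cA)$-bimodule and $H_2=\cA(-,\pi-)$ is an $(\cA,\cC_2)$-bimodule. Put
$$Q_1=\co(\cC_1\otimes_{\cI_1}H_1\to H_1),\qquad Q_2=\co(H_2\otimes_{\cI_2}\cC_2\to H_2).$$
The bimodule $Q_1$ is acyclic on $\cI_1$. There are no morphisms from $\cI_1$ to the first copy of $\cE$, so induction from this copy is extension by zero. Hence $Q_1$ is induced from it. In the same way, $Q_2$ is induced from the last copy of $\cE$ in $\cC_2$. Thus Lemma \ref{full} applies to $Q=Q_1Q_2$ and $N$.

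Next, $\ind Q_i$ is the cone of $J(\cI_i)\to J_i$. So there are distinguished triangles
$$K(\cI_i)\to K_i\xrightarrow{s_i}\ind Q_i[1],$$
where $s_i$ is $\delta$ followed by the map induced by $H_i\to Q_i$. By part 2 of Proposition \ref{join}, the first arrow is $\eta\otimes1$ for $i=1$ and $1\otimes\eta$ for $i=2$. Both are zero because $\cE$ is large. Hence $s_1$ and $s_2$ are split monomorphisms, and so is
$$s_1\otimes s_2:K_1K_2\to\ind Q[2].$$
Therefore $\theta$ factors through $s_1\otimes s_2$. By Lemma \ref{full}, the resulting morphism $\ind Q\to\ind N$ comes from a morphism $Q\to N$. We take for $\nu$ the composition $H\to Q\to N$.
\end{proof}

\subsection{Two applications}\label{sappl}

The first application kills a defect whose class vanishes. The second one adds a prescribed exceptional collection while changing the defect only by a shift.

\begin{pr}\label{kill}
Let $\cB$ be an $\cA$-category with $[K(\cB)]=0$ in the Grothendieck group of perfect bimodules. Then $\cA$ embeds fully faithfully into $\perf(\cC)$ for an exceptional extension $\cC$ of $\cB$.
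\end{pr}
\begin{proof}
Choose a large $\cE$. By parts 1 and 2 of Proposition \ref{induced} we have $K(\cB)\in\fF_l$ for some $l$, and then $\sigma^{l+1}K(\cB)\sigma^{l+1}\in\fF_l$ as well. Theorem \ref{change} for $\theta=\id$ gives $K(\cC)=0$. Now use part 4 of Proposition \ref{join}.
\end{proof}

\begin{pr}\label{keep}
Let $q:B\to M$ be a morphism of varieties. Put $\cA=D(B)$, and consider $\cB=D(M)$ as an $\cA$-category via $q^*$. Let $\cE_0$ be a saturated $\cA$-category with a full exceptional collection.

Then there is an $\cA$-category $\cC$ that contains $\cB$ and $\cE_0$ as full subcategories over $\cA$, is an exceptional extension of $\cB$, and has defect isomorphic to a shift of $K(\cB)$.
\end{pr}
\begin{proof}
First we choose $\cE$. Let $q_!$ be the left adjoint to $q^*$. Let $\Lambda_0\subset K_0(B)$ be generated by the image of $K_0(\cE_0)$ and the class of a generator $G$. Every element of $K_0(M)$ is the sum of an integer and a nilpotent. So the subring $R\subset K_0(M)$ generated by $[q_*\cO_B]$ and $[q_!\cO_B]$ is a finitely generated abelian group. Hence
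$$\Lambda=\Lambda_0+q^*\bigl(R\cdot(q_*\Lambda_0+q_!\Lambda_0)\bigr)$$
is finitely generated too. By the projection formula it is stable under $q^*q_*$ and $q^*q_!$. Choose objects $G_1=G,G_2,\dots,G_t$ whose classes generate $\Lambda$. Let $\cE$ be a large join power of $\cE_0*\com_{G_1}*\dots*\com_{G_t}$.

Put $L=K(\cB)$ and $J=J(\cE)$. For $u,v\in\cA$ write $\langle u|v\rangle=\cA(-,u)\otimes\cA(v,-)$. Since $\cE$ has a full exceptional collection, the subgroup of $K_0$ generated by $\fF_1$ is spanned by the classes of the $\langle u|v\rangle$ with $[u],[v]\in\Lambda$. This subgroup contains $[J]$. It is stable under multiplication by $[L]=[\Delta]-[J(\cB)]$ on both sides, because
$$J(\cB)\langle u|v\rangle\cong\langle q^*q_*u|v\rangle,\qquad \langle u|v\rangle J(\cB)\cong\langle u|q^*q_!v\rangle.$$
By part 1 of Proposition \ref{induced} there is a $k$ such that
$$JL,\quad LJ,\quad L\oplus L[1]\quad\text{lie in }\fF_k.$$

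Put $\tau=\sigma[-1]$. As $\eta=0$, we have $J\cong\Delta\oplus\tau$, and so $\tau^aJ\cong J\tau^a\cong\tau^a\oplus\tau^{a+1}$. Let $N>0$ be even. Let $I$ (resp. $I'$) be the sum of the $\tau^aJ$ over even (resp. odd) $a$ with $0\le a<N$. Then
$$\tau^N\oplus I\cong\bigoplus_{a=0}^N\tau^a\cong\Delta\oplus I'.$$
We use this isomorphism first on the left of $L$ and then on the right. This gives
$$\tau^NL\tau^N\oplus V\cong L\oplus V',\quad\text{where } V=IL\tau^N\oplus LI,\quad V'=I'L\tau^N\oplus LI'.$$
Both $V$ and $V'$ are sums of bimodules of the form $\tau^a(JL)\tau^N$ and $(LJ)\tau^a$. So they lie in $\fF_k$, by part 2 of Proposition \ref{induced}. The bimodule $W=\tau^NL\tau^N\oplus L[1]$ is the cone of a split monomorphism $V\to L\oplus L[1]\oplus V'$. Hence $W\in\fF_{2k}$, and this bound does not depend on $N$.

Now take $l=2k+1$ and $N=l+1$. We apply Theorem \ref{change} to the inclusion $\theta$ of the summand $\sigma^NL\sigma^N$ into $W[2N]$. Its fibre is $L[2N]$.
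\end{proof}

\section{Geometric realization of exceptional extensions}\label{sgeom}

In \ref{saway} and \ref{scay} we realize those extensions of $D(Z)$ whose gluing functor factors through an ambient variety. In \ref{sreal} we reduce arbitrary exceptional extensions to these ones. The ambient varieties required for this reduction are constructed in \ref{spairs}.

We call a smooth subvariety a {\it zero locus} if it is the zero scheme of a section of a vector bundle whose rank equals its codimension.

\subsection{Adding exceptional objects away from a subvariety}\label{saway}

The next lemma is close to results of Eisenbud and Schreyer \cite{es} on direct images of vector bundles.

\begin{lem}\label{image}
Let $V$ be a variety and $W\in D(V)$. Then there are an iterated projective bundle $p:P\to V$ and a shift $\mathcal{L}$ of a line bundle on $P$ such that $p_*\mathcal{L}\cong W$.
\end{lem}
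\begin{proof}
After a shift, $W$ is a complex of vector bundles $W^0\to\dots\to W^k$. If $k>0$, pull it back to $V\times\p^1$. Add the term $W^k\boxtimes\cO(-1)^{\oplus2}$ in degree $k-1$, and map it to the last term by the surjection $\cO(-1)^{\oplus 2}\to\cO$. This does not change the direct image on $V$. The last differential is now surjective, so the new complex is quasi-isomorphic to a complex of vector bundles in degrees $0,\dots,k-1$. After $k$ such steps we get a vector bundle $\cV$. We can make it non-zero by adding $\cO(-1)$ on one more factor $\p^1$. Then we take $\cO(1)$ on $P=\p(\cV)$.
\end{proof}

\begin{pr}\label{away}
Let $M$ be a rational variety and let $i:Z\to M$ be a smooth divisor. Let $\cD$ be a saturated exceptional extension of $D(M)$, and let $\lambda:\cD\to D(M)$ be left adjoint to the inclusion.

Then there exist a rational variety $V$, a zero locus $i':Z\to V$ of codimension at least $2$, and a fully faithful $\iota:\cD\to D(V)$ such that $i'^*\iota\cong i^*\lambda$. Moreover, $h(V)$ is a sum of twists of $h(M)$, and $D(V)$ has a semiorthogonal decomposition into copies of $D(M)$.
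\end{pr}
\begin{proof}
Write $\cD=\langle D(M),E_1,\dots,E_t\rangle$. The objects $E_k$ generate the kernel of $\lambda$. So it suffices to arrange that $i'^*\iota$ is $i^*$ on $D(M)$ and kills all the $E_k$. Indeed, the unit of the adjunction then gives $i'^*\iota\cong i^*\lambda$.

We use induction on $t$. For $t=0$ take $V=M\times\p^1\supset Z\times\{0\}$ and the pullback functor. Suppose that $V,i',\iota$ have been constructed for $\cD'=\langle D(M),E_1,\dots,E_{t-1}\rangle$. The functor $\homm(-,E_t)$ on $\cD'$ is represented by some $W\in\cD'$. Apply Lemma \ref{image} to $\iota W$. Choose a closed embedding $e:P\to\p^N$ of codimension at least $2$ and a point $o\notin e(P)$. Let $V'$ be the blow-up of $V\times\p^N$ along $(p,e)(P)$, and let $g:V'\to V$ be the projection.

Let $S$ be the pullback of $\mathcal{L}$ to the exceptional divisor, considered as an object of $D(V')$. Since $P$ is rational, $\mathcal{L}$ is exceptional. By the blow-up formula \cite{orlbl}, $S$ is exceptional, $g^*$ is fully faithful, and $\homm(S,g^*-)=0$. Besides, $g_*S=p_*\mathcal{L}\cong\iota W$, so that $\homm(g^*\iota-,S)\cong\homm(-,W)$. By part 3 of Proposition \ref{known}, $g^*\iota$ extends to an embedding of $\cD$ that sends $E_t$ to $S$.

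The subvariety $Z\times\{o\}$ is a zero locus in $V\times\p^N$ and does not meet the centre of the blow-up. Hence it is a zero locus in $V'$, and it does not meet the support of $S$. The last assertions follow from the projective bundle and blow-up formulas.
\end{proof}

\subsection{The Cayley trick}\label{scay}

Let $i':Z\to V$ be the zero locus of a section of a bundle $\cV$ of rank $c\ge2$. This section gives a section of $\cO(1)$ on $\p(\cV)$, whose zero divisor $Y$ is smooth. The projection $g:Y\to V$ is a $\p^{c-2}$-bundle over $V\setminus Z$. Over $Z$ it is the $\p^{c-1}$-bundle $p:\widehat Z=\p(\cV|_Z)\to Z$. Let $\alpha:\widehat Z\to Y$ be the inclusion.

\begin{pr}\label{cayley}
1. $h(Y)\cong (h(Z)\otimes\lef^{c-1})\oplus\bigoplus_{k=0}^{c-2}h(V)\otimes\lef^k$.

2. The functors $g^*$ and $\Psi=\alpha_*p^*$ are fully faithful. The category $D(Y)$ has a semiorthogonal decomposition into $\Psi D(Z)$ and $c-1$ copies of $D(V)$.

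3. We have $\homm(g^*v,\Psi z)\cong\homm(i'^*v,z)$ and $\homm(\Psi z,g^*v)=0$.
\end{pr}
\begin{proof}
For 1 see \S3 of \cite{jiang}. Its consequence for Hodge numbers also follows from the equality $[Y]=[V][\p^{c-2}]+[Z][\mathbb{A}^{c-1}]$ in the Grothendieck ring of varieties. Assertion 2 is Proposition 2.10 of \cite{orllg}; see also \cite{kkll}.

3. The first formula follows by adjunction, since $g\alpha=i'p$ and $p_*\cO=\cO$. The normal bundle of $\widehat Z$ in $Y$ is the kernel of $p^*\cV|_Z\to\cO(1)$. Hence $\alpha^!g^*v$ is the tensor product of $\cO(-1)$ with an object pulled back from $Z$. Its direct image under $p$ is zero, which gives the second formula.
\end{proof}

\subsection{Split pairs; the realization theorem}\label{sreal}

\begin{defi}
A {\it split pair} $(M,Z)$ consists of a rational variety $M$ and a smooth connected divisor $Z\subset M$ with the following property. There are a quasi-projective scheme $U$, an \'etale morphism $U\to M$ that is an isomorphism over $Z$, and a morphism $U\to Z$ that is the identity on $Z$.
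\end{defi}

If $(M,Z)$ is a split pair, then so is $(M\times\p^m,Z\times\p^m)$.

\begin{theo}\label{real}
Let $(M,Z)$ be a split pair. Then every saturated exceptional extension of $D(Z)$ embeds fully faithfully into $D(Y)$ for a rational variety $Y$ with the following properties.

1. $h(Y)$ is the sum of a single twist of $h(Z)$ and of twists of $h(M)$.

2. $D(Y)$ has a semiorthogonal decomposition into a single copy of $D(Z)$ and copies of $D(M)$.
\end{theo}
\begin{proof}
Write the given extension as $\langle\cE_0,D(Z)\rangle$, where $\cE_0$ has a full exceptional collection. Its gluing bimodule is $(e,z)\mapsto\homm(\gamma e,z)$ for some functor $\gamma:\cE_0\to D(Z)$.

We can assume that $U$ is connected. By resolution of singularities there is a variety $B\supset U$ to which the two given morphisms extend. Denote the extensions by $q:B\to M$ and $\rho:B\to Z$, and the inclusions by $i:Z\to M$ and $j:Z\to B$. Then $qj=i$ and $\rho j=\id$.

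{\it Step 1: we enlarge $D(M)$.} Consider $\cE_0$ as a $D(B)$-category via $\rho^*\gamma$. Let $\cC\supset\cB=D(M)$ be given by Proposition \ref{keep}. By means of $j^*$ we can also regard $\cB$, $\cC$, and $D(B)$ as $D(Z)$-categories. The structure functor is then $i^*$ on $\cB$ and $\gamma$ on $\cE_0\subset\cC$. We mark the bimodules $J$ and $K$ by a subscript that shows the base. There are natural morphisms
\begin{equation}\label{three}
J_Z(\cB)\to J_Z(\cC)\to J_Z(D(B)).
\end{equation}
Their composition corresponds to the transformation $j^*q^*q_*j_*\to j^*j_*$. It is an isomorphism by flat base change, because $U\to M$ is \'etale and the preimage of $Z$ in $U$ is $Z$.

On the other hand, the cone of this composition is obtained from $K_B(\cB)$ by induction along $j^*$. The cone of the second arrow of (\ref{three}) is obtained in the same way from $K_B(\cC)$, which is a shift of $K_B(\cB)$. So both cones vanish, and
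\begin{equation}\label{same}
J_Z(\cB)\to J_Z(\cC)\quad\text{is an isomorphism.}
\end{equation}

{\it Step 2: we construct a new embedding of $D(Z)$.} Let $\cG$ be the gluing of $\cC$ and $D(Z)$ along
$$\varphi(c,z)=\cC(c,-)\otimes_\cB\homm(i^*-,z).$$
Composition gives a morphism $\varphi\to\res\Delta$. It makes $\cG$ a $D(Z)$-category whose structure functor $\pi$ is the identity on $D(Z)$. We have $\ind\varphi=J_Z(\cB)$. By part 1 of Proposition \ref{join}, $J_Z(\cG)$ is the homotopy pushout of
$$J_Z(\cC)\leftarrow J_Z(\cB)\to\Delta.$$
By (\ref{same}), the map $\Delta\to J_Z(\cG)$ is an isomorphism. Its composition with $\varepsilon$ is the identity, so $K_Z(\cG)=0$. Thus
$$F:D(Z)\to\perf(\cG),\qquad F(z)=\homm(\pi-,z),$$
is fully faithful. For $e\in\cE_0\subset\cG$ we have $F(z)(e)=\homm(\gamma e,z)$.

{\it Step 3: we restore semiorthogonality.} Let $\cE_0'$ be a new copy of $\cE_0$. Let $\cG'$ be the gluing of $\cE_0'$ and $\cG$ along the bimodule $(e,x)\mapsto\cG(e,x)$. In $\perf(\cG')$ there are no morphisms from $F(D(Z))$ to $\cE_0'$, and the morphisms in the other direction form the bimodule $\homm(\gamma e,z)$. By part 3 of Proposition \ref{known}, the given extension embeds into $\perf(\cG')$.

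{\it Step 4: we realize $\cG'$.} Let $\cC'\subset\cG'$ be the full subcategory formed by $\cE_0'$ and $\cC$. Then $\cD=\perf(\cC')$ is an exceptional extension of $D(M)$. Let $\lambda:\cD\to D(M)$ be left adjoint to the inclusion. By construction, $\cG'$ is the gluing of $\cC'$ and $D(Z)$ along
$$\cC'(c,-)\otimes_\cB\homm(i^*-,z)\cong\homm(i^*\lambda c,z).$$
Take $V,i',\iota$ from Proposition \ref{away}, and let $Y$ be obtained from $Z\subset V$ as in \ref{scay}. By part 3 of Proposition \ref{cayley}, the subcategories $g^*\iota\cD$ and $\Psi D(Z)$ of $D(Y)$ are semiorthogonal. Their gluing bimodule is
$$\homm(i'^*\iota c,z)\cong\homm(i^*\lambda c,z).$$
Hence they generate a copy of $\perf(\cG')$.

The variety $Y$ is birational to a product of $V$ with a projective space, so it is rational. Properties 1 and 2 follow from Propositions \ref{away} and \ref{cayley}.
\end{proof}

\subsection{Existence of split pairs}\label{spairs}

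We obtain a retraction by making the normal bundle very negative, as in Grauert's study of exceptional sets \cite{gra}.

\begin{pr}\label{pairs}
Let $Z_0$ be a variety of dimension $n>0$. Then there are a split pair $(M,Z)$ and a birational morphism $Z\to Z_0$ such that $M$ is obtained from $\p^{n+1}$ by blowing up smooth centres of dimension less than $n$.
\end{pr}
\begin{proof}
The variety $Z_0$ is birational to a hypersurface in $\p^{n+1}$. Take an embedded resolution of this hypersurface. Then resolve the rational map from its strict transform to $Z_0$, performing the blow-ups in the ambient variety. We get an iterated blow-up $M_1$ of $\p^{n+1}$ of the required kind and a smooth divisor $Z=\{z=0\}\subset M_1$ with a birational morphism to $Z_0$.

Let $A$ be a sufficiently high power of an ample line bundle on $M_1$. Then $A$ and $A(Z)$ are very ample, and
\begin{equation}\label{van}
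H^1(Z,T_Z\otimes A^k)=0\quad\text{for all }k\ge1.
\end{equation}
Let $t$ be a general section of $A(Z)$, and let $M$ be the blow-up of $M_1$ along the smooth subscheme $\{z=t=0\}$. The strict transform of $Z$ is isomorphic to $Z$, and its conormal bundle is $A|_Z$. The sections $t$ and $za$, where $a$ runs through a basis of $H^0(A)$, define a morphism $M\to S=\p^N$. Its fibre over $s=(1:0:\dots:0)$ is $Z$.

The obstructions to extending $\id_Z$ to morphisms from the successive infinitesimal neighbourhoods of $Z\subset M$ to $Z$ lie in the groups (\ref{van}). So the formal completion of $M$ along $Z$ retracts onto $Z$. By Grothendieck's existence theorem (\cite{ega}, 5.4.1), this retraction comes from a morphism $M\times_S\spe\widehat\cO_{S,s}\to Z$.

The functor that sends an $S$-scheme $S'$ to the set of morphisms $M\times_SS'\to Z$ is locally of finite presentation. Artin's approximation theorem (\cite{art}, Theorem 1.12) therefore gives an affine \'etale neighbourhood $(S',s')$ of $(S,s)$ and a morphism $M\times_SS'\to Z$ that is the identity on the fibre over $s'$. We shrink $S'$ so that $s'$ is its only point over $s$, and put $U=M\times_SS'$.
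\end{proof}

\section{The main embedding result}\label{smain}

In \ref{sthm} we combine the previous sections. In \ref{sorl} we apply the result to assertion (\ref{conj}).

\subsection{Embeddings with multiplicity one}\label{sthm}

\begin{theo}\label{main}
Let $X$ be a variety that is $K$-dominated by a variety $Z_0$ of dimension $n>0$. Then there exist a rational variety $Y$, a fully faithful functor $D(X)\to D(Y)$, a birational morphism of varieties $Z\to Z_0$, and integers $a,m\ge0$ with the following properties.

1. $h(Y)\cong\bigoplus_{i=a}^{a+m}(h(Z)\otimes\lef^i)\oplus N$, where $N$ is a sum of twists of motives of varieties of dimension less than $n$.

2. $D(Y)$ has a semiorthogonal decomposition into $m+1$ copies of $D(Z)$ and derived categories of varieties of dimension less than $n$.

3. $h^{p,q}(Y)\le h^{n,0}(Z_0)$ if $p-q=n$, and $h^{p,q}(Y)=0$ if $p-q>n$.
\end{theo}
\begin{proof}
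Let $(M,Z)$ be given by Proposition \ref{pairs}. By Proposition \ref{dom}, $X$ is $K$-dominated by $Z$. Proposition \ref{isom} then makes $D(Z\times\p^m)$ into a $D(X)$-category whose defect has class zero. By Proposition \ref{kill}, $D(X)$ embeds into a saturated exceptional extension of $D(Z\times\p^m)$. We embed this extension into $D(Y)$ by Theorem \ref{real}, applied to the split pair $(M\times\p^m,Z\times\p^m)$.

The projective bundle and blow-up formulas decompose $h(M\times\p^m)$ into twists of motives of varieties of dimension less than $n$. They decompose $D(M\times\p^m)$ into the derived categories of the same varieties. This gives 1 and 2.

The summand $N$ contributes only to the $h^{p,q}$ with $|p-q|<n$. Among the numbers $h^{p,q}$ with $p-q\ge n$, the summand $h(Z)\otimes\lef^i$ contributes only to $h^{n+i,i}$. Its contribution is $h^{n,0}(Z)=h^{n,0}(Z_0)$. This gives 3.
\end{proof}

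\begin{coro}\label{curves}
Let $C$ be a curve. The following conditions on a variety $X$ are equivalent.

1. $X$ is $K$-dominated by $C$.

2. $D(X)$ embeds fully faithfully into $D(Y)$ for a variety $Y$ whose derived category has a semiorthogonal decomposition into copies of $D(C)$ and exceptional objects.

3. Such a $Y$ can be chosen to be rational, with each Hodge structure $H^{2i+1}(Y,\z)$ either zero or isomorphic to $H^1(C,\z)(-i)$.

If $X$ is a curve, these conditions hold if and only if $\jac(X)$ is a direct factor of a power of $\jac(C)$.
\end{coro}
\begin{proof}
Condition 1 implies 3 by the theorem for $n=1$. In this case $Z=C$, and $N$ is a sum of powers of $\lef$. Clearly 3 implies 2. The remaining assertions follow from Proposition \ref{dom}.
\end{proof}

\subsection{Orlov's conjecture}\label{sorl}

\begin{coro}\label{orlov}
1. Let $X$ be the Klein quartic. There is a fully faithful functor $D(X)\to D(Y)$, where $Y$ is a rational variety whose odd Betti numbers are all at most $2$. Assertion (\ref{conj}) fails for this functor.

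2. For the same $X$ and every $n>0$, the category $D(X^n)$ embeds into $D(Y)$ for a variety $Y$ with $h^{p,q}(Y)\le1$ whenever $p-q=n$. Here $h^{n,0}(X^n)=3^n$.

3. Let $Z_0$ be any variety of dimension $n>0$ with $h^{n,0}(Z_0)\ne0$. Let $X_s$ be the product of $Z_0$ and the blow-up of $\p^2$ in $s$ points. Then there is a fully faithful functor $D(X_s)\to D(Y)$ such that $h(X_s)_\q$ is not a summand of any sum of $s$ Tate twists of $h(Y)_\q$.
\end{coro}
\begin{proof}
1. The curve $X=\{x^3y+y^3z+z^3x=0\}$ has the automorphism $g=\operatorname{diag}(\zeta^4,\zeta^2,\zeta)$, where $\zeta=e^{2\pi\sqrt{-1}/7}$. Its eigenvalues on $H^0(X,\Omega^1)$ are $\zeta,\zeta^2,\zeta^4$. So the endomorphism $g+g^2+g^4$ of $\jac(X)$ acts on the tangent space by the scalar
$$\beta=\zeta+\zeta^2+\zeta^4=(-1+\sqrt{-7})/2.$$
Thus the period lattice is a torsion-free module over the principal ideal domain $\z[\beta]$. It is free of rank $3$, and we recover the classical isomorphism $\jac(X)\cong E^3$, where $E=\com/\z[\beta]$.

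Corollary \ref{curves} for $C=E$ gives $Y$. The cohomology of $h(X)\otimes\lef^k$ has dimension $6$ in degree $2k+1$. So this motive cannot be a summand of $h(Y)$, even rationally.

2. By part 1 of Proposition \ref{dom}, $X^n$ is $K$-dominated by $E^n$. Apply part 3 of Theorem \ref{main}.

3. The second factor of $X_s$ has a full exceptional collection, so $X_s$ is $K$-dominated by $Z_0$. Take $Y$ from Theorem \ref{main}. The K\"unneth formula gives $h^{n+1,1}(X_s)\ge(s+1)h^{n,0}(Z_0)$. For a sum of $s$ twists of $h(Y)$ the corresponding Hodge number is at most $s\,h^{n,0}(Z_0)$.
\end{proof}

\section{Concluding remarks}\label{slast}

We note what remains of (\ref{conj}) and what our construction does not give.

\subsection{The restrictions that remain}

\begin{rema}
1. Proposition 1 of \cite{orlmot} shows that a fully faithful functor forces
$$\sum_{p-q=n}h^{p,q}(X)\le\sum_{p-q=n}h^{p,q}(Y).$$
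So the integer $m$ in Theorem \ref{main} has to grow with $X$. The same inequality shows that the bounds $2$ and $1$ in parts 1 and 2 of Corollary \ref{orlov} cannot be lowered.

2. The proof of that proposition uses $\dim X+\dim Y+1$ twists of $h(Y)_\q$. Part 3 of Corollary \ref{orlov} for a curve $Z_0$ shows that this number cannot be replaced by a function of $\dim X$ alone, already for threefolds.
\end{rema}

\subsection{The dimension of $Y$}

We do not estimate $\dim Y$. It depends on the lengths of the filtrations provided by Thomason's theorem in Propositions \ref{kill} and \ref{keep}, and on the ranks of the bundles in Lemma \ref{image}. In particular, the construction does not treat the case $\dim X=\dim Y$, and it produces no derived equivalences.

\end{document}
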